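\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\bH}{\mathbf H}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title[Global rigidity of TNS actions]{Global rigidity of volume preserving TNS actions with a single Anosov element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth volume preserving $\ZZ^k$ action on a closed manifold is smoothly conjugate to an affine action on an infranilmanifold, if it contains one Anosov diffeomorphism and no two of its Lyapunov functionals are negatively proportional. This settles the Katok--Spatzier conjecture for volume preserving totally non-symplectic $\ZZ^k$ actions. Nothing is assumed about the topology of the manifold, the uniform hyperbolicity of other elements, multiplicities, Jordan blocks or resonances. The main step is a regularity theorem for measurable invariant sections, which holds without any uniform hyperbolicity.
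\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Katok and Spatzier conjectured that a higher rank abelian Anosov action without rank one factors is smoothly conjugate to an algebraic action (see \cite{SV} for the history). For $\ZZ^k$ actions the models are affine actions on infranilmanifolds. If the manifold is already known to be an infranilmanifold, the problem is solved. After work of Rodriguez Hertz \cite{RH} and of Fisher, Kalinin and Spatzier \cite{FKS1,FKS2}, Rodriguez Hertz and Wang \cite{RW} showed that one Anosov element is enough in that case.

On an arbitrary manifold the model has to be built from the dynamics. This has been done for actions with an Anosov element in every Weyl chamber, under further conditions. Kalinin and Spatzier \cite{KSp}, and later Spatzier and Vinhage \cite{SV}, treated one-dimensional coarse Lyapunov foliations. Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} allowed higher dimensional ones which carry invariant conformal structures. Totally non-symplectic (TNS) actions were studied by Kalinin and Sadovskaya \cite{KSa1,KSa2} and by Damjanovi\'c and Xu \cite{DX2}, assuming quasiconformality or pinching, together with joint integrability or absence of resonances. The supply of Anosov elements is a serious hypothesis. It makes the coarse Lyapunov distributions continuous, and for $\RR^k$ actions the conjecture fails without it \cite{V}. For the related problems on semisimple groups and their lattices see \cite{DSVX,LM}.

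Here we prove the conjecture for all volume preserving TNS actions of $\ZZ^k$. We assume a single Anosov element, and we use none of the other conditions just listed. To our knowledge, no classification of abelian actions with a single Anosov element was available except where the manifold can be identified beforehand.

Our starting point is the proof of cocycle rigidity by Damjanovi\'c and Xu \cite{DX1}, which develops an idea of Katok, Ni\c tic\u a and T\"or\"ok \cite{KNT}. They lift the Lyapunov distributions of an algebraic TNS action to the extension defined by a bunched cocycle and prove that the lifts are regular. Any two of the lifts lie in the unstable distribution of one element. Their sum is therefore involutive, and the holonomy of the resulting horizontal foliation trivializes the cocycle. We apply this scheme to the derivative cocycle of the action itself. There is then no bunching and no algebraic base, and the distributions are only measurable.

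The proof has three steps. First we show that measurable invariant sections are smooth along almost every stable manifold. By TNS, the restrictions of such a section to different coarse Lyapunov leaves are polynomially equivalent, and a count of returns shows that the symmetry group of one restriction has an open orbit. Transitive symmetry groups on leaves go back to Katok and Spatzier \cite{KS96,KS97}, who obtain them as limits of isometries. Our count needs only subexponential distortion, which is why conformality can be dropped. Second, the pairwise argument of \cite{DX1} gives a measurable horizontal action of a nilpotent group on a bundle of frames. This step also draws on the measurable developing map of Katok and Rodriguez Hertz \cite{KR} for actions of maximal rank, and on the use of generators and relations in \cite{SV}. The Anosov element enters only in the third step, where an induction on the lower central series shows that the orbit maps are continuous. The use of transverse affine structures to extend holonomies there is in the spirit of Ghys \cite{Gh}.

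\section{Setting and statements}

\subsection{Anosov actions and affine models}
Throughout, $M$ is a closed connected $C^\infty$ manifold and $\alpha$ is a $C^\infty$ action of $\ZZ^k$ on $M$ preserving a smooth volume $m$ of total mass one. We write $cx$ for $\alpha(c)x$ and $c^n$ for $\alpha(nc)$. The action is \emph{Anosov} if some element $f=\alpha(c_0)$ is an Anosov diffeomorphism. In that case $m$ is ergodic for $f$, and the stable and unstable foliations $W^s,W^u$ of $f$ are absolutely continuous and have dense leaves.

An \emph{infranilmanifold} is a closed manifold $\Gamma\backslash N$, where $N$ is a simply connected nilpotent Lie group and $\Gamma\subset N\rtimes\mathrm{Aut}(N)$ acts freely and contains a lattice of $N$ with finite index. A map of $\Gamma\backslash N$ is \emph{affine} if it lifts to an element of $N\rtimes \mathrm{Aut}(N)$.

\subsection{Lyapunov functionals and the TNS condition}
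Let $m$ be ergodic. The multiplicative ergodic theorem gives a finite set $\Delta$ of linear functionals on $\RR^k$ and a measurable invariant splitting $TM=\bigoplus_{\lambda\in\Delta}E^\lambda$, such that $c$ has exponent $\lambda(c)$ on $E^\lambda$. An element $c\in\ZZ^k$ is \emph{regular} if $\lambda(c)\ne0$ for all $\lambda\in\Delta$. We call $\alpha$ \emph{totally non-symplectic} (TNS) if $0\notin\Delta$ and no element of $\Delta$ is a negative multiple of another. This condition concerns the measure $m$ only.

A \emph{smooth equivariant bundle} is a $C^\infty$ vector bundle over $M$ with a lift of $\alpha$ to an action by $C^\infty$ vector bundle automorphisms. Tensor bundles are examples.

\subsection{Statements of the main results}

\begin{maintheorem}\label{thm:main}
Let $\alpha$ be a $C^\infty$ volume preserving TNS action of $\ZZ^k$ on a closed connected manifold. If one element of $\alpha$ is Anosov, then $\alpha$ is $C^\infty$ conjugate to an affine action on an infranilmanifold.
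\end{maintheorem}

The proof rests on the following result, which needs no Anosov element.

\begin{maintheorem}\label{thm:reg}
Let $\alpha$ be a $C^\infty$ volume preserving ergodic TNS action of $\ZZ^2$, and let $v$ be a measurable invariant section of a smooth equivariant bundle. Then on almost every Pesin stable manifold of a regular element, $v$ agrees almost everywhere with a $C^\infty$ section.
\end{maintheorem}

\begin{remark}
Resonances and non-abelian models do occur. Let $\ZZ^4\subset SL(5,\ZZ)$ be a group of units of a totally real quintic field, with Lyapunov functionals $\lambda_1,\dots,\lambda_5$. It acts on a compact quotient of the free two-step nilpotent group on five generators. The functionals of this action are $\lambda_i$ and $\lambda_i+\lambda_j$, $i<j$, and it is TNS.
\end{remark}

\begin{remark}
Both the volume and the TNS condition are used in the proof of Theorem \ref{thm:reg}. We make no claim about the Katok--Spatzier conjecture without them.
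\end{remark}

\begin{coro}\label{cor}
Let $\alpha$ be a $C^\infty$ volume preserving Anosov action of $\ZZ^k$ on $M$.
\begin{enumerate}
\item If $\alpha$ is TNS, then all its regular elements are Anosov.
\item If $\dim M=k+1\ge3$ and $\Delta$ spans $(\RR^k)^*$, then $\alpha$ is $C^\infty$ conjugate to an affine action.
\end{enumerate}
\end{coro}

Outline of the paper: Section \ref{sec:prel} collects the results we quote. Section \ref{sec:poly} sets up normal forms, and Section \ref{sec:reg} proves the regularity of invariant sections. The horizontal action is constructed in Section \ref{sec:hor} and compared with the stable holonomies of $f$ in Section \ref{sec:hol}. The main results are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prel}

From here to the end of Section \ref{sec:hol}, $\alpha$ is a volume preserving ergodic TNS action of $\ZZ^2$.

\subsection{Weights and good times}
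A \emph{bounded bundle} is a measurable normed vector bundle $U$ of finite rank with a linear lift of $\alpha$ in which every element has bounded norm. Smooth equivariant bundles are bounded. So are invariant measurable subbundles, quotients and tensor products of bounded bundles. A bounded bundle splits as $U=\bigoplus U^\sigma$, where the \emph{weights} $\sigma$ are linear functionals and, almost everywhere,
\[
\|(c^n|_{U^\sigma_x})^{\pm1}\|=\exp(\pm n\sigma(c)+o(n)).
\]
Weights add under tensor products. By recurrence, measurable equivariant linear maps preserve weights. In particular an invariant section has weight $0$.

Fix $c$ and finitely many measurable functions on $M$. For almost every $x$ there is a set of times $n$, with density as close to $1$ as we wish, along which these functions are bounded at $c^nx$. We call them \emph{good times}; the functions will be clear from the context. Consecutive good times satisfy $n_{i+1}-n_i=o(n_i)$.

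We will use Kesten's theorem \cite{Ke}: if the Birkhoff sums of an integrable function over a probability preserving map tend to $+\infty$ almost everywhere, then its Birkhoff averages have a positive limit almost everywhere.

\subsection{Lyapunov laminations}
A \emph{ray} is a maximal set of positively proportional elements of $\Delta$. Rays are cyclically ordered in the plane $(\RR^2)^*$. An \emph{arc} is a nonempty intersection of $\Delta$ with an open sector of angle less than $\pi$. For regular $c$, the set $\Delta(c)=\{\lambda\in\Delta:\lambda(c)<0\}$ is an arc. Every arc is obtained from some $\Delta(c)$ by deleting end rays one at a time. We say that $c$ \emph{contracts} the arc $I$ if $c$ is regular and $I\subset\Delta(c)$. The TNS condition says that
\begin{equation}\label{eq:TNS}
\text{any two elements of $\Delta$ lie in a common arc.}
\end{equation}

The following facts are standard in Pesin theory; see \cite{BP,LS,LY}, and \cite{BRW,KKR} for actions.

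\begin{enumerate}
\item[(L1)] For each arc $I$, the distribution $E^I=\bigoplus_{\lambda\in I}E^\lambda$ is tangent almost everywhere to an invariant measurable lamination $W^I$ by injectively immersed $C^\infty$ Euclidean spaces. The lamination $W^{\Delta(c)}$ is the stable lamination of $c$, and $W^I(x)\subset W^J(x)$ if $I\subset J$. If $c$ contracts $I$, there is $\delta>0$ such that $c^nQ$ has leafwise diameter $O(e^{-\delta n})$ for every compact subset $Q$ of almost every leaf.
\item[(L2)] If $c$ contracts $I$, there is a measurable partition $\xi$ subordinate to $W^I$ such that $c\xi$ refines $\xi$. The atoms $(c^n\xi)(x)$ shrink to $x$ as $n\to+\infty$ and exhaust $W^I(x)$ as $n\to-\infty$.
\item[(L3)] For regular $c$, the conditional measures of $m$ along $W^{\Delta(c)}$ are equivalent to leaf volume. If $Z$ is conull, then for almost every $x$ the union of the leaves $W^{\Delta(c)}(y)$, $y\in Z\cap W^{\Delta(-c)}(x)$, contains a set of positive measure.
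\end{enumerate}

Base points of leaves will always be taken in an invariant conull set on which the almost everywhere statements proved so far hold. We call such points \emph{generic}.

\subsection{Two rigidity theorems}

\begin{theorem}[Benoist--Labourie \cite{BL}]\label{thm:BL}
A transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold, which has $C^\infty$ stable and unstable distributions and preserves a $C^\infty$ connection, is $C^\infty$ conjugate to an affine map of an infranilmanifold.
\end{theorem}

A homeomorphism commuting with an affine Anosov map is affine (see \cite{Wa} and \cite[Proposition 2.18]{Hu}). So an Anosov action on a manifold homeomorphic to an infranilmanifold is topologically conjugate to an affine action, its \emph{linearization}. A \emph{rank one factor} of an affine action is an algebraic quotient of positive dimension on which a finite index subgroup acts through a cyclic group. The next statement combines Theorem 1.1 of \cite{RW} with its corollary on exotic infranilmanifolds.

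\begin{theorem}[Rodriguez Hertz--Wang \cite{RW}]\label{thm:RW}
A $C^\infty$ Anosov action of $\ZZ^k$ on a manifold homeomorphic to an infranilmanifold is $C^\infty$ conjugate to an affine action if its linearization has no rank one factor.
\end{theorem}

\section{Polynomial sections along Lyapunov laminations}\label{sec:poly}

This section is a version for sections of the theory of non-stationary normal forms \cite{GK,KSa3,Me}; compare also \cite{BEFR}. We give the proofs because we need the grading by weights and its behavior on subleaves.

Fix an arc $I$, put $W=W^I$, and let $V$ be a smooth equivariant bundle. Let $\cJ^r(x)$ be the space of $r$-jets at $x$ of sections of $V$ over $W(x)$. It is a quotient of the space of $r$-jets on $M$, so $\cJ^r$ is a bounded bundle. The kernel of $\cJ^r\to\cJ^{r-1}$ has weights $\mu-\lambda_1-\dots-\lambda_r$, with $\mu$ a weight of $V$ and $\lambda_i\in I$. On an element contracting $I$ these weights tend to $+\infty$ with $r$. Hence the weight $\sigma$ part of $\cJ^r(x)$ stabilizes as $r\to\infty$, and defines a finite dimensional space $\cJ_\sigma(x)$ of infinite jets.

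\begin{prop}\label{prop:poly}
There are measurable equivariant families of spaces $\cV_\sigma(x)$ of $C^\infty$ sections of $V$ over $W(x)$ with the following properties. For the trivial line bundle we denote them by $\cP_\sigma(x)$.
\begin{enumerate}
\item Taking the jet at $x$ is an isomorphism $\cV_\sigma(x)\to\cJ_\sigma(x)$.
\item If $U$ is a bounded bundle, any measurable equivariant family of linear maps $U_x\to C^\infty(W(x),V)$ sends $U^\sigma_x$ into $\cV_\sigma(x)$.
\item Let $t\in\RR$, and let $a\in\RR^2$ satisfy $\lambda(a)\le0$ for all $\lambda\in I$. Then the spaces $\bigoplus_{\sigma(a)\le t}\cV_\sigma(x)$ and $\bigoplus_{\sigma(a)<t}\cV_\sigma(x)$ are the same for all generic points $x$ of a leaf.
\item Choose $z_i\in\cP_{-\lambda_i}(x)$ whose differentials form a basis of $(E^I_x)^*$, and $e_j\in\cV_{\mu_j}(x)$ whose values form a basis of $V_x$. Then $z=(z_i)$ is a diffeomorphism of $W(x)$ onto a Euclidean space, $z(x)=0$, and $(e_j)$ is a frame over all of $W(x)$. The monomials $z^\beta e_j$ of weight $\sigma$ form a basis of $\cV_\sigma(x)$.
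\end{enumerate}
\end{prop}

We call the elements of $\bigoplus_\sigma\cV_\sigma(x)$ \emph{polynomial sections}, and $(z,e)$ a \emph{polynomial chart} at $x$. Charts will be chosen measurably in $x$.

\begin{proof}
Let $c$ contract $I$, let $Q\subset W(x)$ be compact, and let $l\le r$. At good times, a ball of fixed radius about $c^nx$ in its leaf has bounded $C^{r+1}$ geometry. Let $s$ be a section over this ball whose $r$-jet at $c^nx$ vanishes. For large $n$, Taylor's formula and (L1) give
\begin{equation}\label{eq:flat}
\|c^{-n}s\|_{C^l(Q)}\le C\exp\big((C_l-(r+1-l)\delta)n\big)\,\|s\|_{C^{r+1}}.
\end{equation}
Here $C_l$ bounds the growth rate of the derivatives of $c^{\pm n}$ up to order $l$. It does not depend on $r$.

(1) Let $\zeta\in\cJ_\sigma(x)$. Choose sections $s_n$ on $M$, linearly in $\zeta$, which have the same $r$-jet along $W$ at $c^nx$ as $c^n\zeta$, and whose $C^{r+1}$ norms are at most $\exp(n\sigma(c)+o(n))$. For consecutive good times $n<n'$, the section $s_n-c^{n-n'}s_{n'}$ obeys the same bound, and its $r$-jet along $W$ at $c^nx$ vanishes. If $r$ is large compared with $l$, then \eqref{eq:flat} shows that $c^{-n}s_n$ converges in $C^l(Q)$ along good times. Comparing two sets of choices at common good times, \eqref{eq:flat} also shows that the limit does not depend on the choices or on $r$. For the same reason it commutes with the action of $\ZZ^2$. So the limit is $C^\infty$ and has jet $\zeta$. We define $\cV_\sigma(x)$ as the space of these limits.

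(2) The jet at $x$ of the image of $u\in U^\sigma_x$ lies in $\cJ_\sigma(x)$. Subtracting the section given by (1), we get an equivariant family $u\mapsto s(u)$ of sections with zero jet at the base point. At good times $\|s(c^nu)\|_{C^{r+1}}=O(e^{C'n})$, with $C'$ independent of $r$. Since $s(u)=c^{-n}s(c^nu)$, \eqref{eq:flat} with $l=0$ and $r$ large gives $s(u)=0$.

(3) Let $s\in\cV_\sigma(x)$ and let $y\in W(x)$ be generic. For each $r$, at good times $c^ns$ has $C^{r+1}$ norm at most $\exp(n\sigma(c)+o(n))$ on a ball of fixed radius about $c^nx$, and hence on one about $c^ny$. So every weight $\tau$ occurring in the jet of $s$ at $y$ satisfies $\tau(c)\le\sigma(c)$. There are finitely many such weights. Let $s'\in\bigoplus\cV_\tau(y)$ have the same jet at $y$ as $s$. Applying \eqref{eq:flat} to $c^n(s-s')$, at times which are good for both points, gives $s=s'$. The inequality $\tau(c)\le\sigma(c)$ holds for every $c$ contracting $I$. As $a$ is a limit of positive multiples of such elements, $\tau(a)\le\sigma(a)$. Exchanging $x$ and $y$ proves (3).

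(4) By (2), a product of polynomials of given weights is a polynomial whose weight is the sum. The functions $z_i$ vanish at $x$ because their weights are nonzero. The jets of the monomials $z^\beta e_j$, $|\beta|\le r$, form a basis of $\cJ^r(x)$. This proves the last assertion.

At good times, the chart at $c^nx$ is an embedding and a frame on a ball of fixed radius, and its image contains a fixed neighborhood of $0$. Its pullback by $c^n$ is a polynomial chart at $x$. So it is obtained from $(z,e)$ by a polynomial automorphism $F_n$ and an invertible polynomial matrix. By (L1), $z$ is an embedding and $e$ is a frame on every compact set. The coefficients of the $i$-th component of $F_n$ are at most $\exp(n\lambda_i(c)+o(n))$, so $F_n(w)\to0$ for every $w$. Thus $F_n(w)$ is eventually in the image of the chart at $c^nx$, and $w$ is in the image of $z$.
\end{proof}

For a ray $\chi$, let $z_\chi$ denote the coordinates $z_i$ with $\lambda_i\in\chi$.

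\begin{coro}\label{cor:sub}
Let $J$ be an arc and $(z,e)$ a polynomial chart of $W^J(x)$ at $x$.
\begin{enumerate}
\item For an arc $I\subset J$, the leaf $W^I(x)$ is given by $z_i=0$ for $\lambda_i\notin I$. The other coordinates and the frame restrict to a polynomial chart of $W^I(x)$.
\item If $\chi\ne J$ is an end ray of $J$, then $W^{J\setminus\chi}(y)$ is a fiber of $z_\chi$ for every generic $y\in W^J(x)$.
\item For every arc $I$, the conditional measures of $m$ along $W^I$ are equivalent to leaf volume.
\end{enumerate}
\end{coro}

\begin{proof}
By Proposition \ref{prop:poly}(2), restriction to $W^I(x)$ preserves polynomials and their weights. If $\lambda_i\notin I$, then $\lambda_i$ is not a sum of elements of $I$, so $z_i$ restricts to zero. Now (1) follows from Proposition \ref{prop:poly}(4).

For (2), choose $a$ on which $\chi$ vanishes and $J\setminus\chi$ is negative. The algebra $\RR[z_\chi]=\bigoplus_{\sigma(a)\le0}\cP_\sigma(x)$ depends only on the leaf. So the fibers of $z_\chi$ do not depend on the base point, and we apply (1) at $y$. Part (3) follows from (L3), (2) and Fubini's theorem, by deleting one end ray at a time.
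\end{proof}

In particular, a measurable set is null if and only if it meets almost every leaf of $W^I$ in a null set. We use this freely.

\section{Regularity of invariant sections}\label{sec:reg}

The goal of this section is the following precise form of Theorem \ref{thm:reg}.

\begin{prop}\label{prop:reg}
Let $v$ be a measurable invariant section of a smooth equivariant bundle $V$, and let $I$ be an arc. For almost every $x$ there is a section in $\cV_0(x)$ which equals $v$ at $x$ and almost everywhere on $W^I(x)$.
\end{prop}

It is enough to show that $v$ agrees almost everywhere with a smooth section on almost every leaf. Indeed, Proposition \ref{prop:poly}(2) then applies with $U$ the trivial line bundle, and the set of points where $v$ differs from its smooth version is null.

\subsection{The section on a coarse Lyapunov leaf}
Fix a ray $\chi$, a functional $\lambda_0\in\chi$ and a nonzero $a\in\ker\lambda_0\subset\RR^2$. A weight which vanishes on $a$ has the form $-t\lambda_0$, and we call $t$ its \emph{degree}.

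Take a polynomial chart of $W^\chi(y)$ at $y$. Its coordinates $z_1,\dots,z_d$ have positive degrees. Let $e_1,\dots,e_q$ be the frame vectors whose weights vanish on $a$. Proposition \ref{prop:poly}(3), applied to $a$ and to $-a$, shows that $\bigoplus_{\sigma(a)=0}\cV_\sigma(y)$ depends only on the leaf. So at every generic point of the leaf, $e_1,\dots,e_q$ span $\bigoplus_{\mu(a)=0}V^\mu$. Since $v$ takes values in $V^0$, its restriction to $W^\chi(y)$ is described by a measurable map
\[
\Psi_y:\RR^d\to\RR^q,
\]
which we consider up to null sets.

Let $\bH$ be the group of bundle automorphisms $(z,w)\mapsto(F(z),A(z)w)$ of $\RR^d\times\RR^q$ which, together with their inverses, preserve polynomial functions and polynomial sections and do not raise degrees. We write $\gamma(z)=F(z)$ for $\gamma\in\bH$. For $t$ large, the action on functions and sections of degree at most $t$ embeds $\bH$ as a closed group of block triangular matrices. Let $|\gamma|$ be the larger of the norms of $\gamma$ and $\gamma^{-1}$ in this representation. On a fixed ball of $\RR^d$, the map $z\mapsto\gamma(z)$ has Lipschitz constant $O(|\gamma|)$.

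The group $\bH$ acts continuously on measurable sections, for the topology of local convergence in measure. So the stabilizer $S_y$ of $\Psi_y$ is a closed Lie subgroup. By Proposition \ref{prop:poly}(3), for generic $y'\in W^\chi(y)$ the change of charts is an element $T_{y'y}\in\bH$. It satisfies $T_{y'y}\Psi_{y'}=\Psi_y$ and $T_{y'y}(0)=z(y')$.

\subsection{Invariance along the other rays}
Put $I_\pm=\{\lambda\in\Delta:\pm\lambda(a)<0\}$ and $J_\pm=I_\pm\cup\chi$. By TNS,
\begin{equation}\label{eq:three}
\Delta=I_+\sqcup\chi\sqcup I_- .
\end{equation}
Both $I_+$ and $I_-$ are nonempty, since $\sum(\dim E^\lambda)\lambda=0$. The middle part of the next proof is an instance of Ledrappier's invariance principle \cite{Le}.

\begin{lemma}\label{lem:inv}
If $y,y'$ are generic points of the same leaf of $W^{J_+}$, or of the same leaf of $W^{J_-}$, then $\Psi_{y'}\in\bH\Psi_y$.
\end{lemma}

\begin{proof}
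By symmetry we consider $J_+$. Let
\[
V_{\le}=\bigoplus_{\mu(a)\le0}V^\mu,\qquad V_<=\bigoplus_{\mu(a)<0}V^\mu,\qquad \bar V=V_\le/V_< .
\]
Take a polynomial chart $(z,e)$ of $W^{J_+}(x)$. The weight of a coordinate $z_i$ is nonnegative on $a$, and vanishes there exactly when $\lambda_i\in\chi$. Proposition \ref{prop:poly}(3) therefore has two consequences. First, at all generic points of the leaf, $V_\le$ and $V_<$ are spanned by the $e_j$ with $\mu_j(a)\le0$ and $\mu_j(a)<0$ respectively. So the images $\bar e_1,\dots,\bar e_q$ form a frame of $\bar V$. Second, a change of base point transforms $z_\chi$ and $\bar e$ by polynomials in $z_\chi$ alone. This transformation belongs to $\bH$, by the same statement for an element contracting $J_+$.

In particular, the frames $\bar e$ define an equivariant trivialization of $\bar V$ along the leaves of $W^{I_+}$, which are fibers of $z_\chi$. We claim that the image $\bar v$ of $v$ in $\bar V$ is essentially constant on almost every such leaf. Let $U(x)\subset\bar V_x$ be the space of directions of the affine hull of the essential range of $\bar v$ on $W^{I_+}(x)$. This is an invariant measurable subbundle. Suppose that $U\ne0$.

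Let $c$ contract $I_+$ and take $\xi$ as in (L2). Define $U_n(x)$ like $U(x)$, using the atom $(c^n\xi)(x)$ in place of the leaf. These spaces decrease with $n$, and $U_n(x)=c^nU_0(c^{-n}x)$. Their dimensions have equal integrals, so they coincide almost everywhere. Letting $n\to-\infty$ shows that they equal $U(x)$.

Let $\eta_n(x)$ be the law of $\bar v(y_1)-\bar v(y_2)$, where $y_1,y_2$ are independent and distributed by the conditional measure on $(c^n\xi)(x)$. Then $\eta_n(x)=c^n_*\eta_0(c^{-n}x)$, and $\eta_n(x)\to\delta_0$ by martingale convergence. The measure $\eta_0(x)$ is not carried by a hyperplane of $U(x)$. So there are $\epsilon>0$ and a set $K$ of positive measure such that $\eta_0(x)\{|\theta|\ge\epsilon\}\ge\epsilon$ for all $x\in K$ and all unit covectors $\theta$ on $U(x)$. It follows that
\[
\|c^n|_{U(c^{-n}x)}\|\to0\quad\text{along the times with }c^{-n}x\in K.
\]
Apply Kesten's theorem to the logarithm of the determinant on $U$, over the first return map of $c^{-1}$ to $K$. It shows that the sum of the weights of $U$, counted with multiplicity, is negative on $c$. But this sum is a multiple of $\lambda_0$, and elements contracting $I_+$ exist on both sides of $\ker\lambda_0$. This contradiction proves the claim.

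Thus, off a null subset of $M$, the components of $\bar v$ on $W^{J_+}(x)$ are a function of $z_\chi$. This null set meets almost every leaf of $W^\chi$ in a null set. By Corollary \ref{cor:sub}(1), for generic $y\in W^{J_+}(x)$ the map $\Psi_y$ is that same function, written in a chart based at $y$. The changes of chart lie in $\bH$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:K}
There are a set $K$ with $m(K)>0$ and a constant $R_0$ such that for all $y,y'\in K$, some $\gamma\in\bH$ with $|\gamma|\le R_0$ takes $\Psi_y$ to $\Psi_{y'}$.
\end{lemma}

\begin{proof}
Choose $c$ with direction close to $a$ and $\lambda_0(c)<0$. By \eqref{eq:three}, $\Delta(c)=J_+$ and $\Delta(-c)=I_-\subset J_-$. By Lemma \ref{lem:inv} and (L3), there is $x$ such that $\Psi_y\in\bH\Psi_x$ for a set of $y$ of positive measure. Now write $\bH$ as a countable union of compact sets.
\end{proof}

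\subsection{Symmetries of a leaf}

\begin{lemma}\label{lem:sym}
For almost every $y$, the map $\Psi_y$ agrees almost everywhere with a smooth map in a neighborhood of $0$.
\end{lemma}

\begin{proof}
The conclusion holds at $y$ if the orbit $S_y(0)$ is open. Indeed, by Fubini's theorem this orbit then contains a point $z_0$ such that $\Psi_y(F(z_0))=A(z_0)\Psi_y(z_0)$ for Haar almost every $(F,A)\in S_y$. The right side is smooth on $S_y$. By continuity it is constant on the fibers of the submersion $(F,A)\mapsto F(z_0)$, so it descends to a smooth map on the orbit.

The set where the conclusion holds is invariant. Arguing by contradiction, we may therefore assume that $\dim S_y(0)<d$ for almost every $y$.

\emph{An upper bound.} Let $B_R=\{\gamma\in S_y:|\gamma|\le R\}$. We claim that there is $\kappa$, depending only on $\bH$, such that
\begin{equation}\label{eq:cover}
\mathrm{Leb}\{z:\operatorname{dist}(z,B_R(0))\le\rho\}\le C(y)R^\kappa\rho\qquad(R\ge1,\ 0<\rho\le1).
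\end{equation}
Cover $B_R$ by Euclidean balls of matrices of diameter $1/(2R)$. Their number is polynomial in $R$. Two elements $\gamma,\gamma'\in B_R$ of one ball satisfy $\|\gamma^{-1}\gamma'-1\|\le1/2$. So $B_R$ is covered by polynomially many sets $\gamma B_2$ with $\gamma\in B_R$. Since $B_2$ is compact and the orbit has dimension less than $d$, the set $B_2(0)$ is covered by $C(y)\rho^{1-d}$ balls of radius $\rho$. Each $\gamma$ enlarges these radii by a factor $O(R)$. This proves \eqref{eq:cover}.

\emph{Construction of symmetries.} Let $c$ contract $\chi$. In the charts at $y$ and $c^{-n}y$, the map $c^{-n}$ is an element of $\bH$ which preserves the grading. Write it as $D^{-n}u_n(y)$, where $D\in\bH$ is the diagonal linear map acting by $e^{\sigma(c)}$ on polynomials of weight $\sigma$. On $\RR^d$ the map $D$ is a contraction, of norm $e^{-\delta}$ say, and $u_n(y)$ fixes $0$. Because $\bH$ does not raise degrees, $|D^n\gamma D^{-n}|\le C|\gamma|$ for all $\gamma\in\bH$ and $n\ge0$.

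Shrink the set $K$ of Lemma \ref{lem:K} so that, on $K$, the norms defined by the monomials are uniformly comparable to the norms on the finitely many spaces $\cJ_\sigma$ involved. Then for almost every $y\in K$ we have $|u_n(y)|=e^{o(n)}$ along the times with $c^{-n}y\in K$. Fix $\epsilon>0$ with $(2\kappa+1)\epsilon<\delta$, and let
\[
K_n=\{y\in K\cap c^nK:\ |u_n(y)|\le e^{\epsilon n}\}.
\]
Then $\limsup m(K_n)=\limsup m(K\cap c^nK)\ge m(K)^2$.

Let $y,y'\in K_n$ lie on one leaf of $W^\chi$, with $|T_{y'y}|\le R_1$. Choose $\gamma$ with $|\gamma|\le R_0$ taking $\Psi_{c^{-n}y}$ to $\Psi_{c^{-n}y'}$. Since $v$ is invariant, the element
\[
\gamma'=T_{y'y}\,u_n(y')^{-1}\,D^n\gamma D^{-n}\,u_n(y)
\]
fixes $\Psi_y$. It satisfies
\[
|\gamma'|\le Ce^{2\epsilon n},\qquad \|\gamma'(0)-z(y')\|\le Ce^{(\epsilon-\delta)n},
\]
with $C$ depending on $R_0$ and $R_1$. The second bound holds because $D^n\gamma(0)=O(e^{-\delta n})$. By \eqref{eq:cover}, for fixed $y$ the set of all such $y'$ has Lebesgue measure $O(e^{((2\kappa+1)\epsilon-\delta)n})$, which tends to zero.

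Let $m_y$ be the conditional measures for a partition subordinate to $W^\chi$. They are absolutely continuous, and $R_1$ is arbitrary. Hence $1_{K_n}(y)\,m_y(K_n)\to0$ for almost every $y$. On the other hand
\[
\int1_{K_n}(y)\,m_y(K_n)\,dm=\int m_y(K_n)^2\,dm\ge m(K_n)^2,
\]
which does not tend to zero. This contradicts dominated convergence.
\end{proof}

\subsection{The proof of Proposition \ref{prop:reg}}
At good times of an element contracting $\chi$, the neighborhood in Lemma \ref{lem:sym} has definite size. Pulling it back shows that $v$ has a smooth version on the whole leaf $W^\chi(y)$. This proves the proposition for rays.

We continue by induction on the number of rays in $I$. Let $\chi\ne\chi'$ be the end rays of $I$, and write the coordinates on $W^I(x)$ as $(z_\chi,z')$. Let $\psi$ be a component of $v$ in the polynomial frame. By Corollary \ref{cor:sub} and the inductive hypothesis, $\psi$ is almost everywhere a polynomial on almost every fiber of $z_\chi$, and on almost every fiber of $z_{\chi'}$. So, up to null sets, it is a polynomial in $z'$ and in $z_\chi$ separately.

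Its degree in $z'$ is bounded for $z_\chi$ in a set $Z$ of positive measure. Interpolation at finitely many typical values of $z'$ gives a polynomial in $(z_\chi,z')$ which equals $\psi$ almost everywhere over $Z$. A polynomial in $z_\chi$ is determined by its values on a set of positive measure, so the equality holds almost everywhere on the leaf. \qed

\section{The horizontal action}\label{sec:hor}

We now run the pairwise integrability argument of \cite{DX1} on the frame bundle. Let $\pi$ denote the projection of a frame to its base point.

\begin{prop}\label{prop:N}
There is a graded nilpotent Lie algebra $\fn=\bigoplus_{\lambda\in\Delta}\fn^\lambda$ with the following properties. Let $L$ be its group of graded automorphisms and $N$ its simply connected group. For an arc $J$, let $N^J$ be the subgroup with algebra $\fn^J=\bigoplus_{\lambda\in J}\fn^\lambda$.
\begin{enumerate}
\item There is an invariant measurable principal $L$-bundle $P$ of graded isomorphisms $p:\fn\to T_xM$. We give it the class of $m$ times Haar measure.
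\item For each arc $J$ there is a measurable right action of $N^J$ on a set of frames equal to $P$ up to null sets. It preserves null sets, commutes with $\ZZ^2$, and satisfies $(p\circ\ell)\cdot g=(p\cdot\ell(g))\circ\ell$ for $\ell\in L$. For almost every $p$, the orbit map $g\mapsto p\cdot g$ is smooth and projects to a diffeomorphism $N^J\to W^J(\pi p)$. The curve $\pi(p\cdot\exp tX)$ has initial velocity $pX$. For $I\subset J$, the actions of $N^I$ and $N^J$ agree on almost every $N^I$-orbit.
\item These actions extend to nonsingular transformations $p\mapsto p\cdot g$, $g\in N$, such that for all $g,g'\in N$ we have $(p\cdot g)\cdot g'=p\cdot gg'$ for almost every $p$.
\end{enumerate}
\end{prop}

\subsection{Lifting the Lyapunov laminations}
Fix an arc $J$ and a generic $x$. The Oseledets projections $\Pi^\lambda$, $\lambda\in\Delta$, are invariant sections of $\mathrm{End}(TM)$. By Proposition \ref{prop:reg} they are polynomial of weight $0$ along $W^J(x)$. So every $E^\lambda$ extends to a smooth subbundle over this leaf, whether or not $\lambda\in J$.

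Take a polynomial frame $(e_j)$ of $TM$ at $x$, with weights $\mu_j$, and replace $e_j$ by $\Pi^{\mu_j}e_j$. This is again a polynomial frame. The polynomial sections of $E^\lambda$ are now the polynomial combinations of the $e_j$ with $\mu_j=\lambda$. We call the constant combinations \emph{parallel}. If $c$ contracts $J$, they are exactly the polynomial sections of $E^\lambda$ all of whose weights satisfy $\sigma(c)\le\lambda(c)$. By Proposition \ref{prop:poly}(3), the notion does not depend on the base point. It is equivariant, and it is compatible with restriction to $W^I$ for $I\subset J$.

Let $X,Y$ be parallel fields of weights $\lambda,\mu\in J$. They are tangent to the leaf. By Proposition \ref{prop:poly}(2), applied to $E^\lambda\otimes E^\mu$, their Lie bracket is polynomial of weight $\lambda+\mu$. So its value at the base point lies in $E^{\lambda+\mu}$, which is zero if $\lambda+\mu\notin\Delta$. This value can be computed on the leaf of the smallest arc containing $\lambda$ and $\mu$, so it does not depend on $J$. By \eqref{eq:TNS} it is defined for \emph{all} pairs $\lambda,\mu\in\Delta$. We obtain an invariant measurable tensor
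\[
B:\Lambda^2TM\to TM,\qquad B(E^\lambda,E^\mu)\subset E^{\lambda+\mu}.
\]
By Proposition \ref{prop:reg} again, $B$ is polynomial of weight $0$ along every $W^J$. If $X,Y$ are parallel along $W^J(x)$, with any weights $\lambda,\mu\in\Delta$, then $B(X,Y)$ is a polynomial section of $E^{\lambda+\mu}$ of weight $\lambda+\mu$. It is therefore parallel. Thus $B$ has constant coefficients in parallel frames.

The isomorphism type of the graded algebra $(T_xM,B_x)$ is invariant under $\ZZ^2$. Orbits of real algebraic groups are locally closed, so by ergodicity this type is constant almost everywhere. Let $(\fn,[\,,])$ represent it, and let $P_x$ be the set of graded algebra isomorphisms $\fn\to T_xM$. We do not yet know that $\fn$ satisfies the Jacobi identity.

A frame $p\in P_x$ extends to a parallel frame over $W^J(x)$, which lies in $P$ at generic points. This identifies $\fn^J$ with a nilpotent Lie algebra of vector fields which frame the leaf. A field of weight $\lambda\in J$ maps $\cP_\sigma$ to $\cP_{\sigma+\lambda}$. So these fields are locally nilpotent derivations of $\RR[z]$, and they are complete. They generate a transitive locally free right action of $N^J$ on the leaf. The action is free because the leaf is simply connected. Let $p\cdot g$ be the value of the parallel frame at the image of $x$ under $g$.

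The frames so obtained over one leaf form a copy of $W^J(x)\times L$, on which $N^J$ acts by diffeomorphisms. By Corollary \ref{cor:sub}(3), the action preserves null sets. The other assertions of (1) and (2) are immediate from the construction.

\subsection{The Jacobi identity}
Call $X\in\fn$ \emph{homogeneous} if it lies in some $\fn^\lambda$. It then defines a nonsingular flow on $P$. If a measurable function $w$ on $P$ has a smooth version on almost every flow line, let $Xw$ be its derivative along the flow. Up to null sets, $Xw$ depends only on the class of $w$.

For $\varphi\in C^\infty(M)$ and $Z\in\fn$, put $\varphi_Z(p)=d\varphi(pZ)$. This function is smooth on almost every $N^J$-orbit, for every arc $J$. Let $X,Y,Z$ be homogeneous. By \eqref{eq:TNS}, $X$ and $Y$ lie in a common $\fn^J$. Computing on $N^J$-orbits, we find that $XY\varphi_Z$ exists and that almost everywhere
\[
X\varphi_Y-Y\varphi_X=\varphi_{[X,Y]},\qquad XY\varphi_Z-YX\varphi_Z=[X,Y]\varphi_Z .
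\]
Since $[X,Y]$ is homogeneous too, these identities give
\[
\varphi_{[[X,Y],Z]}=XY\varphi_Z-YX\varphi_Z-ZX\varphi_Y+ZY\varphi_X .
\]
The cyclic sum of the right side vanishes. As $\varphi$ is arbitrary, $\fn$ is a Lie algebra. Note that we did not need the three weights to lie in a common arc.

For regular $c$, multiplication by $\lambda(c)$ on each $\fn^\lambda$ is an invertible derivation. A real Lie algebra with an invertible derivation is nilpotent, by a theorem of Jacobson \cite{Ja}.

\subsection{The proof of Proposition \ref{prop:N}}
Only (3) remains. Choose a homogeneous basis $X_1,X_2,\dots$ of $\fn$ adapted to the lower central series, so that $[\fn,X_j]$ is spanned by vectors $X_l$ with $l>j$. Put $x_i(t)=\exp tX_i$. Every element of $N$ is uniquely an ordered product $x_1(t_1)x_2(t_2)\cdots$, and elements of $N^J$ involve only the $X_i$ in $\fn^J$. In $N$ we have $x_i(t)x_i(t')=x_i(t+t')$ and, for $i<j$,
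\[
x_i(-t)\,x_j(t')\,x_i(t)=x_j(t')\prod_{l>j}x_l(t_l),
\]
with $t_l$ depending on $t,t'$. By \eqref{eq:TNS}, each of these relations takes place in a single $N^J$. So it also holds, almost everywhere, for the corresponding transformations of $P$.

These relations bring every word to ordered form: collect the letters $x_1$ on the left, then the letters $x_2$, and so on. They therefore present $N$, and (3) follows. \qed

\section{Continuation of stable holonomies}\label{sec:hol}

From now on $f=\alpha(c_0)$ is Anosov. Put $N^s=N^{\Delta(c_0)}$ and $N^u=N^{\Delta(-c_0)}$. Multiplication gives diffeomorphisms from $N^s\times N^u$ and from $N^u\times N^s$ onto $N$.

Let $\cR$ be the set of pairs $(y,y')$ with $y'\in W^s(y)$. Stable leaves are simply connected, so such a pair determines a germ of holonomy from $W^u(y)$ to $W^u(y')$. We topologize $\cR$ by taking the graphs of local holonomies as basic open sets. Then $\cR$ is Hausdorff, and the first projection is a local homeomorphism onto $M$ with the topology of the unstable leaves. A holonomy \emph{continues} along an unstable path if the path lifts to $\cR$, starting from the given pair. Lifts are unique. The monodromy principle also holds: if all paths of a continuous family lift, with continuously varying initial points, then the lifts form a continuous family.

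For $s\in N^s$ and $u\in N^u$, define $\theta_s(u)\in N^u$ and $s_u\in N^s$ by $u\,s_u=s\,\theta_s(u)$. Set
\[
R_{p,s}(u)=\big(\pi(p\cdot u),\ \pi((p\cdot s)\cdot\theta_s(u))\big)\in M\times M .
\]

\begin{prop}\label{prop:hol}
Every stable holonomy continues along every unstable path. For each $s\in N^s$ and almost every $p$, the map $R_{p,s}$ takes values in $\cR$ and is continuous from $N^u$ to $\cR$.
\end{prop}

Let $N=N_1\supset N_2\supset\cdots$ be the lower central series, and let $N^u_j=N_j\cap N^u$. The definitions give
\begin{equation}\label{eq:theta}
\theta_{ss'}=\theta_{s'}\circ\theta_s,\qquad \theta_s(u)\in uN^u_{j+1}\quad\text{for }u\in N^u_j .
\end{equation}
Also $\theta_s(uw)=\theta_s(u)\theta_{s_u}(w)$. By Proposition \ref{prop:N}(3), for fixed $s,u$ and almost every $p$ we therefore have
\begin{equation}\label{eq:R}
R_{p,s}(uw)=R_{p\cdot u,\,s_u}(w)\qquad\text{for all }w\in N^u .
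\end{equation}
We prove the following two statements by downward induction on $j$.
\begin{enumerate}
\item[(a$_j$)] The unstable leaves carry a topological foliation $\cF_j$, invariant under $f$ and under local stable holonomies, which is given by the $N^u_j$-orbits on almost every leaf. Every stable holonomy continues along every path in a leaf of $\cF_j$.
\item[(b$_j$)] For each $s$ and almost every $p$, the map $R_{p,s}$ is continuous from $N^u_j$ to $\cR$.
\end{enumerate}
Both are trivial for large $j$, and for $j=1$ they are the proposition. Assume (a$_{j+1}$) and (b$_{j+1}$).

\subsection{Holonomy along broken paths}

\begin{lemma}\label{lem:line}
Let $X$ be a homogeneous element of the Lie algebra of $N^u_j$, and let $Q=\exp(\RR X)N^u_{j+1}$. For each $s\in N^s$ and almost every $p$, the map $R_{p,s}$ is continuous from $Q$ to $\cR$.
\end{lemma}

\begin{proof}
We may assume $Q\ne N^u_{j+1}$. By \eqref{eq:theta}, $\theta_s(Q)=Q$, and the set of $s$ for which the lemma holds is closed under products. So we may take $s=\exp Y$ with $Y$ homogeneous.

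By \eqref{eq:TNS}, $X$ and $Y$ lie in a common $\fn^J$. On $W^J(\pi p)$, the parallel fields with weights in $\Delta(c_0)$ are tangent to $W^s$ almost everywhere, hence everywhere by continuity. For $u=\exp tX$, both $s_u$ and $\theta_s(u)$ lie in $N^J$. The curves
\[
\tau\mapsto\pi\big(p\cdot u\exp(\tau\log s_u)\big),\qquad0\le\tau\le1,
\]
are thus stable paths which depend continuously on $t$, and their endpoints are $R_{p,s}(u)$. So $R_{p,s}$ is continuous from $\exp(\RR X)$ to $\cR$.

By (a$_{j+1}$) and the monodromy principle, this map extends to a continuous lift $Q\to\cR$ of $u\mapsto\pi(p\cdot u)$. For rational $t$, \eqref{eq:R} and (b$_{j+1}$) show that the lift equals $R_{p,s}$ on $\exp(tX)N^u_{j+1}$. Both maps are continuous into $M\times M$, so they agree on $Q$.
\end{proof}

Fix a homogeneous basis of the Lie algebra of $N^u_j$. A \emph{broken path} is a path in $N^u_j$ which starts at the identity and follows finitely many of the corresponding left invariant fields, each for a rational time. There are countably many broken paths. By Lemma \ref{lem:line} and \eqref{eq:R}, for each $s$ and almost every $p$,
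\begin{equation}\label{eq:broken}
R_{p,s}\ \text{is continuous into $\cR$ along every broken path.}
\end{equation}

\subsection{An invariant affine structure}
Ordered products give coordinates $(x_1,x_2,x_3)$ on $N^u$ with the following properties. The block $x_1$ parametrizes $N^u/N^u_j$, and $(x_1,x_2)$ parametrizes $N^u/N^u_{j+1}$. Right multiplication by $w\in N^u_j$ translates $x_2$ by the class of $w$ in the vector group $N^u_j/N^u_{j+1}$. Through $u\mapsto\pi(p\cdot u)$, these become \emph{algebraic coordinates} on almost every unstable leaf.

Call a local homeomorphism \emph{admissible} if it and its inverse have locally the form
\begin{equation}\label{eq:adm}
(x_1,x_2,x_3)\mapsto\big(h_1(x_1),\ A(x_1)x_2+b(x_1),\ h_3(x_1,x_2,x_3)\big),
\end{equation}
with $A(x_1)$ linear. Changes of algebraic coordinates come from left translations and elements of $L$, so they are admissible. The map $f$ is admissible in algebraic coordinates.

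\begin{lemma}\label{lem:atlas}
There is an atlas of topological charts on all the unstable leaves in which $f$, the changes of chart and all local stable holonomies are admissible. On almost every leaf it is compatible with the algebraic coordinates.
\end{lemma}

\begin{proof}
Let $(p,s)$ satisfy \eqref{eq:broken}, and let $h$ be a local holonomy taking $\pi p$ to $\pi(p\cdot s)$. Consider the set of $u\in N^u_j$ with $\pi(p\cdot u)$ in the domain of $h$, and its component $O$ containing the identity. Endpoints of broken paths inside $O$ are dense in $O$. So on $O$ the graph of $h$ is given by $R_{p,s}$. By \eqref{eq:theta}, on this piece of a level set of $x_1$, the first component of $h$ is constant and the second is an affine function of $x_2$.

Cover $M$ by finitely many local product boxes of $f$. By absolute continuity and Fubini's theorem, for almost every pair of unstable plaques of a box, the preceding paragraph applies at almost every point of the first plaque. The form \eqref{eq:adm} passes by continuity from a dense set of levels of $x_1$ to all levels. Hence the holonomy between almost every pair of plaques is admissible.

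In each box choose a reference plaque whose holonomy to almost every other plaque is admissible. Transport its algebraic coordinates by holonomy to \emph{all} plaques of the box. In these charts, holonomies within a box are the identity. A change of charts between two boxes is locally a holonomy between the reference plaques. It factors through any nearby unstable plaque. Choosing one which is typical for both boxes shows that it is admissible. The same argument applies to $f$. An arbitrary holonomy germ is a composition of maps already considered.
\end{proof}

Define $\cF_j$ by the levels of $x_1$ in this atlas. The levels of $(x_1,x_2)$ define $\cF_{j+1}$, since these two foliations are holonomy invariant and agree on almost every leaf.

\subsection{The proof of Proposition \ref{prop:hol}}
For $y\in M$, let $\mathcal A_y$ be the vector space of the coordinate $x_2$ in a chart at $y$. Different charts are identified by the linear parts $A(x_1)$ at $y$. A path in $\cF_j(y)$ starting at $y$ has a \emph{development}. This is the path in $\mathcal A_y$ obtained by continuing the function $x_2-x_2(y)$ along it through the affine changes of chart. Holonomy germs identify the spaces $\mathcal A_y$ along each stable leaf, and continuation of holonomy preserves developments. The map $f$ acts linearly on the spaces $\mathcal A_y$ and commutes with development.

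For each $y$ choose a box containing a ball of fixed radius about $y$, and give $\mathcal A_y$ the sup norm of its chart. There are finitely many boxes, and after shrinking them slightly we may assume that their charts and inverse charts are uniformly continuous. So there is $\rho>0$ such that the cube of radius $\rho$ about any $y$ lies in its chart. There is also $n_0$ such that $f^{-n_0}$ maps this cube into the cube of radius $\rho/2$ about $f^{-n_0}y$. Hence $f^{-n_0}:\mathcal A_y\to\mathcal A_{f^{-n_0}y}$ has norm at most $1/2$. We draw two conclusions.

\begin{enumerate}
\item[(i)] Every path in $\mathcal A_y$ starting at $0$ is a development. Indeed, its image under $f^{-n}$ fits in a cube when $n$ is large.
\item[(ii)] If two paths from $y$ in $\cF_j(y)$ have the same development, then a holonomy continues along one if and only if it continues along the other. Indeed, their images under $f^{-n}$ lie in one cube when $n$ is large, and have the same coordinates $x_1,x_2$ there. So the two paths are joined by a continuous family of paths in leaves of $\cF_{j+1}$. Now use (a$_{j+1}$) and the monodromy principle.
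\end{enumerate}

Fix a stable leaf and a path $\omega$ starting at $0$ in its common space $\mathcal A$. For points $y,y'$ of the leaf, write $y\sim y'$ if the holonomy from $y$ to $y'$ continues along the paths from $y$ with development $\omega$. By (i) and (ii), this is an equivalence relation. Its classes are open, because all sufficiently short holonomies continue along a given compact unstable path. The stable leaf is connected, so there is only one class. This proves (a$_j$).

By (a$_j$) and the monodromy principle, the map $u\mapsto\pi(p\cdot u)$ on $N^u_j$ has a continuous lift to $\cR$ starting at $R_{p,s}(1)$. By \eqref{eq:broken}, the lift equals $R_{p,s}$ at the endpoints of broken paths, which are dense. This proves (b$_j$) and completes the induction. \qed

\section{Proof of the main results}\label{sec:proofs}

Theorem \ref{thm:reg} is Proposition \ref{prop:reg} for $I=\Delta(c)$. We turn to Theorem \ref{thm:main}.

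\subsection{Reduction to rank two}
Let $f=\alpha(c_0)$ be Anosov. If $\lambda,\mu\in\Delta$ are linearly independent, the functional $\lambda(c_0)\mu-\mu(c_0)\lambda$ is nonzero. Choose $c_1\in\ZZ^k$ outside the kernels of these finitely many functionals. Independent elements of $\Delta$ remain independent on the span of $c_0$ and $c_1$, and proportional ones keep their ratio. So the $\ZZ^2$ action generated by $c_0,c_1$ is ergodic and TNS. If it is smoothly conjugate to an affine action, then so is $\alpha$, because all elements commute with $f$. We may therefore assume $k=2$.

\subsection{A locally homogeneous structure}
Let $p\in P$ lie over a generic point $x$. By Proposition \ref{prop:hol}, for every $s\in N^s$ the holonomy from $x$ to $\pi(p\cdot s)$ extends to a homeomorphism $h_s$ between the entire unstable leaves. The conditions $g\in uN^s$ and $g\in sN^u$ define global coordinates $(u,s)\in N^u\times N^s$ on $N$. Put
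\[
\Phi_p(g)=h_s(\pi(p\cdot u)).
\]
In these coordinates and a local product box of $f$, the map $\Phi_p$ is locally a product of two maps. Each is a leaf parametrization followed by a holonomy. So $\Phi_p:N\to M$ is a local homeomorphism, it maps cosets of $N^s$ and $N^u$ into stable and unstable leaves, and it locally preserves null sets in both directions. It is onto because every unstable leaf meets $W^s(x)$. By construction,
\begin{equation}\label{eq:Phi}
\Phi_{p\circ\ell}=\Phi_p\circ\ell\quad(\ell\in L),\qquad c\circ\Phi_p=\Phi_{cp}\quad(c\in\ZZ^2).
\end{equation}

Take $(p\cdot s)\cdot u$ as a jointly measurable version of $p\cdot su$. The second assertion of Proposition \ref{prop:hol} gives $\Phi_p(g)=\pi(p\cdot g)$ for almost every $(p,g)$. By Proposition \ref{prop:N}(3) and continuity, almost every $p$ therefore has the following property: for almost every $g$, the frame $p\cdot g$ lies in $P$ over a generic point, and
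\begin{equation}\label{eq:shift}
\Phi_{p\cdot g}(g')=\Phi_p(gg')\qquad\text{for all }g'\in N .
\end{equation}
We keep only frames in an invariant conull set with this property.

Let $p,q$ be two such frames, and let $\tau$ be a homeomorphism between connected open subsets of $N$ with $\Phi_q\circ\tau=\Phi_p$. It preserves null sets. For almost every $g$ in its domain, $p\cdot g$ and $q\cdot\tau(g)$ lie over the same point, so they differ by some $\ell\in L$. By \eqref{eq:Phi} and \eqref{eq:shift}, $\Phi_p(gg')=\Phi_q(\tau(g)\ell(g'))$ for all $g'$. Uniqueness of lifts gives $\tau(gg')=\tau(g)\ell(g')$ on the domain of $\tau$.

Thus the local inverses of the maps $\Phi_p$ form an atlas with transition maps in $N\rtimes L$. It defines a second smooth structure $M'$ on the topological manifold $M$. By \eqref{eq:Phi}, $\ZZ^2$ acts in these charts by elements of $N\rtimes L$. The foliations $W^s$ and $W^u$ are smooth on $M'$. The connection on $N$ for which left invariant fields are parallel is invariant under $N\rtimes L$. So it defines a smooth invariant connection on $M'$.

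\subsection{The proof of Theorem \ref{thm:main}}
The exponential map of this connection conjugates $Df$ to $f$. For small $\rho$ it maps the $\rho$-ball of $T_yW^s\subset T_yM'$ homeomorphically onto a neighborhood of $y$ in $W^s(y)$, uniformly in $y$. Since $f$ contracts stable discs uniformly, some $Df^n$ maps all these $\rho$-balls into the $\rho/2$-balls. The same holds for $f^{-1}$ and $W^u$. So $f$ is a transitive Anosov diffeomorphism of $M'$. By Theorem \ref{thm:BL}, $M'$ is an infranilmanifold on which $f$ is affine. Hence the whole action on $M'$ is affine, and it is the linearization of $\alpha$.

For $p\in P_x$, the map $D_1\Phi_p\circ p^{-1}:T_xM\to T_xM'$ is independent of $p$ and equivariant, by \eqref{eq:Phi}. So the affine action has Lyapunov functionals $\Delta$ with respect to $m$. For an affine action these are the functionals of its linear part. On a rank one factor they would all be proportional, and none would vanish. Both signs would occur, since the factor preserves volume. This contradicts TNS.

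The linearization therefore has no rank one factor. By Theorem \ref{thm:RW}, the action $\alpha$ on $M$, with its original smooth structure, is $C^\infty$ conjugate to an affine action. \qed

\subsection{The proof of Corollary \ref{cor}}
A regular element of an affine action has hyperbolic linear part, which gives (1). For (2), list the $k+1$ Lyapunov functionals with multiplicity. They span a space of dimension $k$, so up to scale their only linear relation is that their sum is zero. This relation has at least three terms, so no two of them are proportional. Hence $\alpha$ is TNS, and Theorem \ref{thm:main} applies. \qed

\end{document}
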